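\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,thmtools,mathtools,enumitem,geometry}
\usepackage[colorlinks=true]{hyperref}
\usepackage[capitalize]{cleveref}

\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\G{\mathbb{G}}
\newcommand\cO{\mathcal{O}}
\newcommand\cX{\mathcal{X}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cL{\mathcal{L}}
\newcommand\fB{\mathfrak{B}}
\newcommand\dR{\mathrm{dR}}
\newcommand\cris{\mathrm{cris}}
\newcommand\ol{\overline}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
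\numberwithin{equation}{section}

\title[Torsion zero-cycles on K3 surfaces over $p$-adic fields]{Finiteness of torsion zero-cycles on K3 surfaces \\ and abelian surfaces over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Chow group of zero-cycles on a K3 surface or an abelian surface $X$ over a finite extension of $\Q_p$ has finite torsion subgroup. No hypothesis is made on $p$, on the ramification of the field or on the reduction of $X$. Along the way, we show that the image of the $p$-adic regulator on $\CH^2(X,1)$ spans a space containing the Bloch--Kato subspace $H^1_f$, and spans exactly $H^1_g$ for K3 surfaces with good reduction. The required higher Chow cycles are found by deforming configurations of curves until a $p$-adic relation between their intersection points is replaced by an integral one.
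\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective surface over a finite extension $K$ of $\Q_p$. By the work of Bloch and Merkurjev--Suslin, the $\ell$-primary torsion of $\CH_0(X)$ is the sum of a finite group and finitely many copies of $\Q_\ell/\Z_\ell$. The divisible part measures how far the regulator
\[
\reg\colon \CH^2(X,1)\rightarrow H^3(X,\Z_\ell(2))
\]
is from accounting for all cohomology classes with torsion coefficients which are supported on curves. To bound the torsion, one therefore has to construct higher Chow cycles.

If $H^2(X,\cO_X)=0$, products of divisors and constants suffice, and the torsion is finite by a theorem of Colliot-Th\'el\`ene--Raskind \cite{CTR}. Finiteness was long expected for all surfaces. However, Asakura--Saito \cite{ASai} found surfaces of degree at least $5$ in $\mathbb{P}^3$ with infinite $\ell$-primary torsion for $\ell\neq p$, and Asakura \cite{As10} found a quintic with infinite $p$-primary torsion. This leaves open the case of quartics and, more generally, of surfaces with trivial canonical bundle. We refer to \cite{CT} for a survey. In this paper, we settle that case.

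\begin{thm}[\cref{thm:main}]
\label{thm:intro-main}
Let $X$ be a smooth projective surface of Kodaira dimension zero over a finite extension of $\Q_p$, for example a K3 surface or an abelian surface. Then the torsion subgroup of $\CH_0(X)$ is finite.
\end{thm}

Earlier results with $H^2(X,\cO_X)\neq0$ rest on explicit cycles on special surfaces. Spie{\ss} \cite{Sp} treated the prime-to-$p$ torsion on products of two elliptic curves with good reduction. Sreekantan \cite{Sr1,Sr2} constructed cycles on abelian surfaces with prescribed boundary in the special fibre, which again concerns the primes $\ell\neq p$. The $p$-primary torsion is harder to control: one also needs cycles spanning the Bloch--Kato subspace $H^1_f$, which has dimension $21[K:\Q_p]$ for a K3 surface and is invisible in the special fibre. Asakura--Sato \cite{ASat} achieved this for an explicit elliptic K3 surface over $\Q_p$. We prove it in general:

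\begin{thm}[\cref{thm:regulator}]
\label{thm:intro-regulator}
Let $X$ be a K3 surface or an abelian surface over $K$. The image of
\[
\CH^2(X,1)\otimes\Q_p\rightarrow H^1(K,H^2(\ol X,\Q_p(2)))
\]
contains $H^1_f$. If $X$ is a K3 surface with a smooth projective model over $\cO_K$, the image is $H^1_g$.
\end{thm}

Surjectivity onto $H^1_g$ is a folklore conjecture for varieties which come from a number field, see \cite[Conj.\ 1.0.1]{As11}. \cref{thm:intro-regulator} is also a $p$-adic counterpart of the Hodge-$\mathcal D$-conjecture for general complex K3 surfaces and abelian surfaces, proved by Chen--Lewis \cite{CL}.

We argue by duality and study a class $\lambda\in H^3(X,\Q_\ell(1))$ which is orthogonal to all regulators. The objects on which we test $\lambda$ are \emph{webs}, that is, finite configurations of curves on $X$ with some marked intersection points. In Section~\ref{sect:deform}, we show the following, where ``good'' is a mild condition on the singularities of the curves:

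\begin{thm}[\cref{thm:webs}]
Let $X$ be a K3 surface. A class in $H^3(X,\Q_\ell(1))$ which is orthogonal to the image of the regulator vanishes on every good web.
\end{thm}

The reason is a count of parameters. An integral combination of the marked points gives a higher Chow cycle if it is principal on each curve. On a curve of genus $g$ this imposes $g$ conditions, and such a curve moves in a family of dimension $g$. We start from a solution with coefficients in $\Z_p$, approximate the coefficients by integers, and move the curves to restore the conditions. This is modelled on Green's density argument for Noether--Lefschetz loci and on Voisin's work \cite{Vo} on torsion points of sections of Lagrangian fibrations. The main difficulty is to make the relevant derivative invertible. We achieve this by adding a fine net of auxiliary curves, using a gluing theorem for differential forms proved in Section~\ref{sect:gluing}.

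In Section~\ref{sect:flat}, the same gluing theorem and Shimizu's monodromy theorem \cite{Sh} show that $\lambda$ lies in $H^1_g$ when $\ell=p$. By the Beilinson fibre square of Antieau--Mathew--Morrow--Nikolaus \cite{AMMN}, it then extends to a semistable model of an alteration of $X$. In Section~\ref{sect:finite}, we use this extension to pass from rational to integral vanishing:

\begin{thm}[\cref{thm:bounded}]
Let $X$ be a K3 surface and let $\lambda\in H^3(X,\Z_\ell(1))$ be orthogonal to the image of the regulator. Then a nonzero multiple of $\lambda$ is orthogonal to all classes in $H^3(X,\Q_\ell/\Z_\ell(2))$ which are supported on a curve.
\end{thm}

\subsection*{Notations and Conventions}

The field $K$ is a finite extension of $\Q_p$ inside a fixed $\ol\Q_p$, with residue field $k$. We write $\Tr=\Tr_{K/\Q_p}$, and a bar denotes base change to $\ol\Q_p$. The prime $\ell$ may equal $p$. Surfaces over $K$ are smooth, projective and geometrically connected. Cohomology is \'etale, except that $\mu_{\ell^r}$ is taken in the flat topology on schemes over $\cO_K$ or $k$. Cohomology with $\Z_\ell$-coefficients is the inverse limit of that with finite coefficients.

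Analytic always means locally analytic on $K$-points. A $\Q_p$-analytic function on an open subset of $K^n$ is locally a power series in the variables $\sigma(z_i)$, where $\sigma$ runs through the embeddings $K\to\ol\Q_p$. We write $\partial_\sigma$ for the derivative in the variables belonging to $\sigma$. A $K$-valued function is $K$-analytic if and only if $\partial_\sigma$ kills it for all $\sigma\neq\mathrm{id}$.

We often use that a system of linear equations over a field, each involving finitely many unknowns, is solvable as soon as every finite subsystem is.

\section{Recollections on regulators and configurations of curves}

We collect the standard facts which we need and set up the language of webs and charts. Throughout this section, $X$ is a surface over $K$.

\subsection{Torsion cycles}

Let $N^1$ denote the subgroup of cohomology classes supported on a curve. There is an exact sequence
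\begin{equation}
\label{eq:ms}
0\rightarrow \CH^2(X,1)\otimes\Q_\ell/\Z_\ell\xrightarrow{\reg} N^1H^3(X,\Q_\ell/\Z_\ell(2))\rightarrow \CH_0(X)\{\ell\}\rightarrow0,
\end{equation}
and $\CH_0(X)[n]$ is finite for every $n\geq1$, see \cite{CT}. Here, $\CH^2(X,1)$ is generated by sums $\sum(C_i,f_i)$ of curves with rational functions such that $\sum\operatorname{div}f_i=0$, and $\reg$ is the Gysin image of the Kummer classes of the $f_i$. Poincar\'e duality and Tate duality give perfect pairings
\[
\langle\ ,\ \rangle\colon H^3(X,\Z/\ell^r(1))\times H^3(X,\Z/\ell^r(2))\rightarrow\Z/\ell^r .
\]
By a theorem of Saito--Sato \cite{SS} combined with alterations, the group of zero-cycles of degree zero on $X$ is $\ell$-divisible for almost all $\ell$, see also \cite{CT}.

\subsection{Bloch--Kato subspaces}

Let $W$ be a de Rham representation of the Galois group of $K$. The exponential $\exp\colon D_\dR(W)\to H^1(K,W)$ has image $H^1_e$ and kernel $F^0+D_\cris(W)^{\varphi=1}$. The dual exponential $\exp^*\colon H^1(K,W)\to F^0D_\dR(W)$ is the transpose of the exponential of $W^\vee(1)$ with respect to Tate duality and $\Tr$. Its kernel is $H^1_g$. For all this, see \cite[\S3]{BK}.

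Put $V=H^2(\ol X,\Q_p(1))$, so that $V^\vee(1)=V(1)$. The weight-monodromy theorem for surfaces \cite{Mo}, applied to a semistable alteration, shows that Frobenius has weights at most $2$ on $D_\cris(H^2(\ol X,\Q_p))$. Thus $D_\cris(V(1))^{\varphi=1}=0$, and hence
\begin{equation}
\label{eq:codim}
H^1_e(K,V(1))=H^1_f(K,V(1)),\qquad \operatorname{codim}H^1_g(K,V)=\dim_{\Q_p}H^2_\dR(X)/F^2 .
\end{equation}
Since abelian varieties over $K$ have finite torsion, $H^2(K,H^1(\ol X,\Q_p(1)))$ and $H^0(K,H^3(\ol X,\Q_p(2)))$ vanish. We may therefore identify $H^1(K,V)$ with the space of geometrically trivial classes in $H^3(X,\Q_p(1))$, and the regulator induces a map to $H^1(K,V(1))$.

\subsection{Webs}

\begin{defi}
A \emph{web} $Z$ on $X$ consists of finitely many nonconstant maps $\phi_i\colon C_i\to X$ from smooth projective geometrically connected curves and of a finite set $E$ of \emph{edges}. An edge $e$ is an ordered pair of $K$-points $x_e^-\in C_i$, $x_e^+\in C_j$ with $i\neq j$ and the same image in $X$, at which $\phi_i$ and $\phi_j$ are unramified with distinct tangent lines.
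\end{defi}

Different edges may lie over the same point of $X$. For any coefficients, we put
\[
R\Gamma(Z)=\fib\Bigl(\bigoplus_iR\Gamma(C_i)\xrightarrow{\delta}\bigoplus_{e\in E}R\Gamma(K)\Bigr),\qquad R\Gamma(X,Z)=\fib\bigl(R\Gamma(X)\to R\Gamma(Z)\bigr),
\]
where $\delta$ is the difference of the restrictions to $x_e^+$ and $x_e^-$. For $\Lambda=\Z/\ell^r,\Z_\ell,\Q_\ell$, we have $H^2(K,\Lambda(1))=\Lambda$ and an exact sequence
\begin{equation}
\label{eq:web}
\bigoplus_iH^2(C_i,\Lambda(1))\xrightarrow{\delta}\Lambda^E\xrightarrow{b\mapsto[b]}H^3(Z,\Lambda(1))\rightarrow\bigoplus_iH^3(C_i,\Lambda(1)).
\end{equation}

For a vector $n=(n_e)$, let $\partial_in$ be the part of $\sum n_e(x_e^+-x_e^-)$ which lies on $C_i$. We call $n$ a \emph{flow} if every $\partial_in$ has degree zero. Let $J_i$ be the Jacobian of $C_i$. For an integral flow, and by linearity for a $\Q_p$-flow, put
\[
\nu_n=(\log[\partial_in])_i\in\bigoplus_i\operatorname{Lie}J_i=\bigoplus_iH^0(C_i,\Omega^1)^\vee .
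\]
A $\Q_\ell$-flow $n$ is \emph{null} if either $\ell\neq p$, or $\ell=p$ and $\nu_n=0$.

The transpose of $\delta$ is $n\mapsto(\cl\partial_in)_i$, and $J_i(K)$ is the product of a finite group and a lattice in $\operatorname{Lie}J_i$. Kummer theory thus gives the following three facts.
\begin{enumerate}[label=(W\arabic*)]
\item For $b\in\Q_\ell^E$, we have $[b]=0$ if and only if $b\cdot n=0$ for all null flows $n$.
\item If an integer $N$ kills the torsion of all $J_i(K)$ and $n$ is a null $\Z_\ell$-flow, then $\cl\partial_i(Nn)=0$ in $H^2(C_i,\Z_\ell(1))$.
\item Let $\beta\in H^2(C_i,\Q_\ell(1))$. If $\ell\neq p$, then $\beta$ is constant on $C_i(K)$. If $\ell=p$, there is a regular $1$-form $a$ on $C_i$ with $\beta(y)-\beta(x)=\Tr\langle a,\log[y-x]\rangle$.
\end{enumerate}

\begin{lem}
\label{lem:pairing}
Let $n\in\Z_\ell^E$ satisfy $\cl\partial_in=0$ in $H^2(C_i,\Z_\ell(1))$ for all $i$. There is a class $h\in H^3(X,\Z_\ell(2))$ such that, for all $\lambda\in H^3(X,\Z_\ell(1))$:
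\begin{enumerate}[label=(\roman*)]
\item if $\lambda|_Z=[b]$ in $H^3(Z,\Z/\ell^r(1))$, then $\langle\lambda,h\rangle\equiv b\cdot n \bmod \ell^r$;
\item if $\lambda|_Z$ is torsion, then $\langle\lambda,h\rangle=0$.
\end{enumerate}
If $n\in\Z^E$ and all $\partial_in$ are principal, then $h$ can be taken in the image of the regulator.
\end{lem}
\begin{proof}
Let $M$ be the cofibre of the Gysin map $\bigoplus_eR\Gamma(K,\Z_\ell)[-2]\to\bigoplus_iR\Gamma(C_i,\Z_\ell(1))$ transposed to $\delta$. Then $H^1(M)$ pairs with $H^3(Z,\Z_\ell(1))$. The transposes of $b\mapsto[b]$ and of $\lambda\mapsto\lambda|_Z$ are, up to sign, the boundary map $H^1(M)\to\Z_\ell^E$ and the Gysin map $H^1(M)\to H^3(X,\Z_\ell(2))$. By assumption, $n$ lifts to $H^1(M)$, and we take for $h$ the image of a lift, with the appropriate sign. If $\partial_in=\operatorname{div}f_i$, the Kummer classes of the $f_i$ define a lift, whose image is the regulator of $\sum\phi_{i*}(C_i,f_i)$.
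\end{proof}

\subsection{Charts and triangles}

We call a line bundle $L$ on $X$ \emph{sufficiently ample} if it is very ample and $H^j(X,\Omega^1\otimes L^{-m})=0$ for $j\leq1$ and all $m\geq1$. This holds for high powers of any ample bundle.

Fix such an $L$, a point $x\in X(K)$, a Zariski neighbourhood $U_0$ of $x$, and three smooth curves $C_1,C_2,C_3\in|L|$ through $x$ with distinct tangents. Choose \'etale coordinates $(s,t)$ at $x$ and local equations $h_j$ of $C_j$ whose linear terms are $s$, $t$ and $s+t$. The members of $|L|$ near $C_j$ have local equations $h_j+\sum_m\tau_me_m$, where we may assume $e_1(x)=1$ and $e_m(x)=0$ for $m>1$. Let $B\subset X(K)$ be the ball $|s|,|t|\leq\rho$ and let $\fB_j\subset|L|(K)$ be the ball $|\tau|\leq\rho$. After rescaling to unit balls, the equations tend to $s+\tau_1$, $t+\tau_1$ and $s+t+\tau_1$ as $\rho\to0$. For small $\rho$, Hensel's lemma therefore gives the following.
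\begin{enumerate}[label=(C\arabic*)]
\item Each $C\in\fB_j$ is smooth and meets $B$ in a disc. Two curves from different families meet in exactly one point of $B$, and do so transversally.
\item Varying only $\tau_1$ puts each $C\in\fB_j$ into a pencil whose members partition $B$. Two such pencils from different families define $K$-analytic coordinates on $B$.
\item For $y\in B$, the tangent vectors at $y$ to members of $\fB_j$ through $y$ contain a nonempty open subset of $T_yX$.
\end{enumerate}
We call $(B,\fB_1,\fB_2,\fB_3)$ a \emph{chart}. We allow ourselves to add to $\fB_3$ one further curve $\Gamma\to X$ with a $K$-point over $x$ at which it is unramified and tangent to $C_3$. By $\Gamma\cap B$ we then mean the corresponding branch.

We always take $\rho$ much smaller than the radius of a fixed chart inside $U_0$, and all forms that we integrate converge on that larger chart. They can then be integrated termwise along the discs $C\cap B$. For a regular $1$-form $a$ on $C$, we have $\int_y^{y'}a=\langle a,\log[y'-y]\rangle$.

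A \emph{web of the chart} is a finite set of its curves, with an edge for each pair from different families, placed at their intersection point in $B$. A \emph{triangle} is such a web $\gamma=(C,D,E)$ with one curve from each family. Going once around it defines a flow, which we also denote by $\gamma$. Given $1$-forms $a_C,a_D,a_E$ on the three discs, we put
\[
\oint_\gamma a=\int_{E\cap C}^{C\cap D}a_C+\int_{C\cap D}^{D\cap E}a_D+\int_{D\cap E}^{E\cap C}a_E .
\]

\section{Gluing differential forms along triangles}
\label{sect:gluing}

Let $X$ be a surface with a finite affine cover $(U_\beta)$ containing $U_0$, and let $\eta=(\eta_{\beta\beta'})$ be a \v{C}ech $1$-cocycle of $\Omega^1_X$. A \emph{trivialisation} of $\eta$ on a smooth variety mapping to $X$ is a $0$-cochain $(a_\beta)$ of regular $1$-forms with $a_{\beta'}-a_\beta=\eta_{\beta\beta'}$. For $\eta=0$, this is a regular $1$-form. Inside a chart, we identify a trivialisation with its component $a_0$. The aim of this section is the following criterion for trivialisations on curves to come from $X$.

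\begin{thm}
\label{thm:gluing}
Fix a chart and a $K$-analytic $1$-form $b$ converging on the larger chart. Suppose given, for every curve $C$ of the chart, a trivialisation $a_C$ of $\eta$ on $C$, and suppose that
\[
\Tr\oint_\gamma(a-b)=0
\]
for every triangle $\gamma$. Then there is a trivialisation $\alpha$ of $\eta$ on $X$ such that $a_C=\alpha|_C$ for all $C$ and $d\alpha_0=db$ on $B$.
\end{thm}

No continuity of $a_C$ in $C$ is assumed. We will use that the obstruction to trivialising $\eta$ on a smooth $C\in|L|$ is the intersection number of $\eta$ with $L$. When it vanishes, the trivialisations form an algebraic affine bundle over the smooth locus of $|L|$, with fibres modelled on $H^0(C,\Omega^1)$.

\subsection{An algebraisation lemma}

\begin{lem}
\label{lem:algebraise}
Let $\alpha$ be a $K$-analytic $1$-form on a neighbourhood of $y\in U_0(K)$ and let $C_0\in|L|$ be smooth and pass through $y$. Suppose that, for every $C\in|L|(K)$ close to $C_0$, the pullback of $\alpha$ to $C$ extends to a trivialisation $a_C$ of $\eta$ on $C$. Then, near $y$, the form $\alpha$ extends to a trivialisation of $\eta$ on $X$.
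\end{lem}
\begin{proof}
A trivialisation on $C$ is determined by its values at finitely many general points near $y$. Hence $a_C$ depends $K$-analytically on $C$.

Fix $C$. We first show that the normal component of $\alpha$ along $C$ is algebraic as well. Let $P$ be a closed point of $C\cap U_\beta$ and put $\tilde\alpha=\alpha+\eta_{0\beta}$. The tangent space of $|L|$ at $C$ is the image of $H^0(X,L)$ in the sections of the normal bundle $L|_C$. As $L$ is very ample, we can choose tangent vectors $\tau,\tau'$ such that $\tau(P)\neq0$ and $f=\tau'/\tau$ satisfies $df(P)\neq0$. On a small Zariski neighbourhood of $P$ in $C$, lift $\tau$ to a section $\xi$ of $T_X|_C$. This trivialises the first order deformation given by $\tau$ over that neighbourhood. The derivative of the $\beta$-component of $a_C$ is therefore an algebraic $1$-form $a'_\xi$ on $C$, regular at $P$. Likewise, $f\xi$ lifts $\tau'$ and gives $a'_{f\xi}$. At the points near $y$ where everything is defined, Cartan's formula reads
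\[
a'_\xi=d(\tilde\alpha(\xi))+\iota_\xi d\tilde\alpha,\qquad a'_{f\xi}=d(f\tilde\alpha(\xi))+f\iota_\xi d\tilde\alpha .
\]
Hence $\tilde\alpha(\xi)\,df=a'_{f\xi}-fa'_\xi$. So $\tilde\alpha(\xi)$ extends to a rational function on $C$ which is regular at $P$. Since $\xi$ is transversal to $C$ at $P$, the restriction of $\tilde\alpha$ to $C$ extends to a section of $\Omega^1_X|_C$ over $C\cap U_\beta$. These sections form a $0$-cochain of $\Omega^1_X|_C$ with coboundary $\eta$.

As $H^0$ and $H^1$ of $\Omega^1_X\otimes L^{-1}$ vanish, this cochain lifts uniquely to a trivialisation $\alpha^C$ of $\eta$ on $X$. It depends $K$-analytically on $C$, again by evaluation at finitely many points. Near $y$, we can write $\alpha^C-\alpha=h_C\,\theta_C$, where $h_C$ is the equation of $C$ and $\theta_C$ is an analytic section of $\Omega^1_X\otimes L^{-1}$. Differentiating in $C$ gives
\[
(\partial_\tau\alpha^C)|_C=\tau\cdot\theta_C|_C\quad\text{in }\Omega^1_X|_C,
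\]
where $\partial_\tau\alpha^C$ is a global $1$-form on $X$. The sections $\tau$ generate $L|_C$, so $\theta_C|_C$ extends to a global section of $(\Omega^1_X\otimes L^{-1})|_C$. This sheaf has no nonzero sections since $L$ is sufficiently ample. Thus $\partial_\tau\alpha^C$ lies in $H^0(X,\Omega^1\otimes L^{-1})=0$. So $\alpha^C$ is constant near $C_0$, and it agrees with $\alpha$ on curves which cover a neighbourhood of $y$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of \cref{thm:gluing}]
We first construct a function $G\colon B\to\Q_p$ such that
\begin{equation}
\label{eq:G}
G(y')-G(y)=\Tr\int_y^{y'}(a_C-b)\qquad\text{for }C\in\fB_1\cup\fB_2\text{ and }y,y'\in C\cap B.
\end{equation}
The quadrilateral formed by $C,C'\in\fB_1$ and $D,D'\in\fB_2$ is the alternating sum of the four triangles which these curves form with a fixed $E\in\fB_3$. So the trace of the integral of $a-b$ around it vanishes. Choose pencils $(C_s)$ in $\fB_1$ and $(D_t)$ in $\fB_2$ as in (C2), and use $(s,t)$ as coordinates on $B$. Define $G(s,t)$ by integrating from a base point $(s_0,t_0)$, first along $C_{s_0}$ and then along $D_t$. The quadrilaterals $(C_{s_0},D_t,C,D_{t'})$ give \eqref{eq:G} for all $C\in\fB_1$. The quadrilaterals $(C_s,D_{t_0},C_{s'},D)$ then give it for all $D\in\fB_2$.

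Next, we show that $G$ is $\Q_p$-analytic. Locally in $s$, choose an analytic family of trivialisations on $C_s$ and an analytic family of $\Q_p$-bases of $H^0(C_s,\Omega^1)$. By \eqref{eq:G},
\[
G(s,t)=I(s,t)+\sum_{j=0}^Nc_j(s)I_j(s,t),\qquad c_j(s)\in\Q_p,
\]
where $I$ is $\Q_p$-analytic, $I_0=1$, and $I_1,\dots,I_N$ are the traces of primitives of the basis. A nonconstant $K$-analytic function on a disc has nonconstant trace, so the $I_j(s,\cdot)$ are linearly independent. Locally in $s$, we can thus choose $N+1$ values of $t$ at which the matrix of the $I_j$ is invertible. For each fixed $t$, the function $G(\cdot,t)$ is $\Q_p$-analytic by \eqref{eq:G} for $D_t$. By Cramer's rule, the $c_j$ are $\Q_p$-analytic, and hence so is $G$.

Along a curve in $\fB_1$, the function $G$ is the trace of a $K$-analytic function. For $\sigma\neq\sigma'$, the bilinear form $\partial_\sigma\partial_{\sigma'}G(y)$ therefore vanishes on $(\sigma e,\sigma'e)$ whenever $e$ is tangent at $y$ to such a curve. By (C3), these pairs are Zariski dense, so $\partial_\sigma\partial_{\sigma'}G=0$. Hence, near any $y\in B$, we have $G=\Tr g$ for a $K$-analytic function $g$.

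By \eqref{eq:G}, the form $dg+b$ pulls back to $a_C$ on every $C\in\fB_1\cup\fB_2$ passing near $y$. \cref{lem:algebraise} extends it to a trivialisation $\alpha^y$ on $X$. If $y$ and $y'$ lie on a common curve $C\in\fB_1\cup\fB_2$, then $\alpha^y-\alpha^{y'}$ is a global $1$-form with zero pullback to $C$, so it vanishes by the Lefschetz theorem. Thus $\alpha=\alpha^y$ is independent of $y$. It satisfies $d\alpha_0=db$ and $\alpha|_C=a_C$ for $C\in\fB_1\cup\fB_2$.

Finally, let $E\in\fB_3$ and $y,y'\in E\cap B$. These points are the ends of a side of a triangle. The closed form $\alpha_0-b$ has integral zero around it, so $\Tr\int_y^{y'}(a_E-\alpha)=0$. As $y'$ is arbitrary, $a_E=\alpha|_E$.
\end{proof}

\section{Deforming webs on K3 surfaces}
\label{sect:deform}

In this section, $X$ is a K3 surface over $K$ and $\omega$ is a nonzero regular $2$-form on $X$. We call a map $\phi\colon C\to X$ from a smooth projective geometrically connected curve \emph{good} if it is birational onto its image and its ramification divisor $R$ satisfies $h^0(C,\cO(R))=1$. Embeddings are good. A web is good if all of its maps are.

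\begin{thm}
\label{thm:webs}
Let $\lambda\in H^3(X,\Q_\ell(1))$ be orthogonal to the image of the regulator. Then $\lambda|_Z=0$ for every good web $Z$ on $X$.
\end{thm}

\subsection{The deformation space of a web}

\begin{lem}
\label{lem:defspace}
The moduli space of stable maps to $X$ is smooth of dimension $g$ at a good map of genus $g$. Nearby maps are good, and the general one is unramified. At an unramified map, $v\mapsto\iota_v\omega$ identifies the tangent space with $H^0(C,\Omega^1)$.
\end{lem}
\begin{proof}
A good map has no automorphisms, and the tangent space is $H^0(C,\mathcal N)$ for the normal sheaf $\mathcal N$. We have $\chi(\mathcal N)=g-1$, and $\omega$ identifies the quotient of $\mathcal N$ by its torsion with $\Omega^1_C(-R)$. Thus $h^1(\mathcal N)=h^0(\cO(R))=1$, which is an open condition, and $h^0(\mathcal N)=g$. On a K3 surface, the moduli space has dimension at least $g$ at such a map, see \cite[\S2]{CGL}. This proves smoothness. By the lemma of Arbarello--Cornalba \cite{AC}, the tangent space at a general point injects into $H^0(\Omega^1_C(-R))$. This space has dimension $g-\deg R$, so $R=0$ there.
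\end{proof}

Since edges are transversal intersections, they deform uniquely with the curves. So a good web $Z$ is the fibre at a $K$-point $t_0$ of a family $(Z_t)_{t\in S}$, where $S$ is \'etale over the product of the moduli spaces of its curves. On a small compact neighbourhood of $t_0$ in $S(K)$, the relative logarithm identifies open subgroups of bounded index in the groups $J_{i,t}(K)$ with lattices. Hence the torsion of these groups is bounded, and $\nu_n(t)$ is $K$-analytic in $t$ and linear in $n$. We call a $\Q_p$-flow $n$ \emph{nondegenerate} if $\nu_n(t_0)=0$ and the derivative of $\nu_n$ at $t_0$ is invertible.

\subsection{Adding a net of curves}

\begin{prop}
\label{prop:net}
Let $Z$ be a good web in which every curve meets an edge. Then $Z$ is contained in a good web $Z'$ with the following properties:
\begin{enumerate}[label=(\roman*)]
\item The map $n\mapsto\nu_n$ from the $\Q_p$-flows on $Z'$ to $\bigoplus_i\operatorname{Lie}J_i$ is surjective.
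\item If all maps of $Z$ are unramified, so are those of $Z'$, and $Z'$ carries a nondegenerate flow.
\end{enumerate}
\end{prop}

We treat each curve $\Gamma$ of $Z$ separately. Choose a chart centred at an unramified $K$-point of $\Gamma$, with $\Gamma$ added to its third family. Choose a primitive $b$ of $\omega$ on the larger chart and, for a triangle $\gamma$, put
\[
\Phi_\gamma=\oint_\gamma b .
\]
This area is a $K$-analytic function of the three curves. Assume for the moment that $\Gamma$ is unramified. The first variation of the area is
\begin{equation}
\label{eq:variation}
d\Phi_\gamma(v)=\oint_\gamma\iota_v\omega .
\end{equation}
In other words, $d\Phi_\gamma=\nu_\gamma$ under the identification of \cref{lem:defspace}. We write $d^2\Phi_\gamma$ for the Hessian in the fixed coordinates on the balls $\fB_j$ and in fixed local coordinates at $\Gamma$. Let $c$ run through a $\Q_p$-basis of $K$. The key point is the following rigidity statement.

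\begin{lem}
\label{lem:rigid}
Assume that $\Gamma$ is unramified. Suppose given, for every curve $C$ of the chart, tangent vectors $v_C$ and $w_{c,C}$ to its moduli space, all of norm at most $1$, such that
\begin{equation}
\label{eq:second}
\Tr\bigl(c\,d^2\Phi_\gamma(v,v)+d\Phi_\gamma(w_c)\bigr)=0
\end{equation}
for all $c$ and all triangles $\gamma$. Then all $v_C$ and $w_{c,C}$ vanish.
\end{lem}
\begin{proof}
\emph{Step 1.} Consider a triangle $(C,D,E)$ whose three curves pass through one point $y$. On nearby triangles, let $\epsilon$ be the difference of the values of the coordinate $s$ at $C\cap E$ and at $D\cap E$. All three sides are of exact order $\epsilon$ and have distinct directions. So the area is $\epsilon^2$ times a unit, and at our triangle we have $d\Phi=0$ and $d^2\Phi(v,v)=\kappa\,d\epsilon(v)^2$ with $\kappa\neq0$. Now \eqref{eq:second} gives $d\epsilon(v)=0$. This says that the normal vectors $v_C(y)$, $v_D(y)$, $v_E(y)$ are the images of a single vector in $T_yX$.

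That vector is determined by any two of the three curves. Replacing one curve at a time, we see that it depends only on $y$. Call it $\xi(y)$ and put $\alpha(y)=\iota_{\xi(y)}\omega$. Then $\alpha$ is a pointwise defined $1$-form on $B$ whose pullback to each curve $C$ is the regular form $\iota_{v_C}\omega$.

\emph{Step 2.} We claim that $C\mapsto v_C$ is continuous on $\fB_1$ and $\Q_p$-analytic on a dense open subset. Keep the given vectors on $\fB_2$ and $\fB_3$. Let $A$ be the set of $(C,v,(w_c))$, with $C\in\fB_1$ and vectors of norm at most $1$, which satisfy \eqref{eq:second} for all triangles containing $C$. This is the zero set of a family of convergent power series on a compact polydisc over $\Q_p$, and finitely many of them suffice by noetherianity. The set $A$ contains the given data.

For any point of $A$ and any $y\in C\cap B$, the argument of Step 1 shows that $v(y)$ is the image of $\xi(y)$. Hence $v=v_C$. So the graph of $C\mapsto v_C$ is a projection of $A$. It is therefore compact, which gives continuity, and subanalytic. By Denef--van den Dries \cite[\S3]{DvdD}, the domain of a subanalytic map is a finite union of $\Q_p$-analytic manifolds on each of which the map is analytic. This proves the claim. The same holds for $\fB_2$.

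\emph{Step 3.} Take $C\in\fB_1$ and $D\in\fB_2$ in these dense open subsets. By (C2), the form $\alpha$ is $\Q_p$-analytic near $C\cap D$. Its pullback to every member of $\fB_1$ is $K$-analytic. So for $\sigma\neq\mathrm{id}$, the bilinear form $\partial_\sigma\alpha$ vanishes on $(\sigma e,e)$ for all tangent vectors $e$ to such curves, and $\partial_\sigma\alpha=0$ by (C3). Thus $\alpha$ is $K$-analytic near $C\cap D$. By \cref{lem:algebraise} with $\eta=0$, it extends to a regular $1$-form on $X$, so it vanishes there. Hence $v_C=0$ and $v_D=0$.

By continuity, $v$ vanishes on $\fB_1$ and $\fB_2$. So $\xi=0$, and $v$ vanishes on $\fB_3$ as well. Now \eqref{eq:variation} and \eqref{eq:second} give $\Tr\oint_\gamma\iota_{w_c}\omega=0$ for all $\gamma$. \cref{thm:gluing} and $H^0(X,\Omega^1)=0$ imply $w_c=0$.
\end{proof}

\begin{proof}[Proof of \cref{prop:net}]
It suffices to find, for each $\Gamma$, a web of its chart which contains $\Gamma$ and satisfies (i) and (ii). Indeed, we can then attach all these webs to $Z$ and add up the nondegenerate flows, and the resulting derivative is block diagonal. Choose an increasing sequence of webs $Z_m\ni\Gamma$ of the chart whose curves become dense in each of the three balls. We show that $Z_m$ works for all large $m$.

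Suppose that (i) fails for infinitely many $m$. For these $m$, there are regular $1$-forms $a^{(m)}_C$ on the curves of $Z_m$, not all zero, with $\Tr\oint_\gamma a^{(m)}=0$ for all triangles in $Z_m$. Trivialise the bundles of regular $1$-forms over the balls, and scale so that the largest norm lies in $(p^{-1},1]$. After passing to a subsequence, the curves at which this norm is attained converge to a curve $C_*$ of the chart. For every $C$ in the chart, choose curves $C^{(m)}$ in $Z_m$ tending to $C$, using the sequence just mentioned for $C_*$. Let $a_C$ be the limit of the forms on $C^{(m)}$ along a fixed nonprincipal ultrafilter. By continuity, $\Tr\oint_\gamma a=0$ for all triangles, while $a_{C_*}\neq0$. This contradicts \cref{thm:gluing}.

Now let $\Gamma$ be unramified and suppose that $Z_m$ has no nondegenerate flow. Let $T$ be the $\Q_p$-vector space with basis the triangles of $Z_m$, define $\Phi_n$ for $n\in T$ by linearity, and let $T_0$ be the subspace where $d\Phi_n(t_0)=0$. For $n\in T_0$, the derivative of $\nu_n$ is the symmetric form $d^2\Phi_n$. Choose $n\in T_0$ for which its rank is maximal, and a vector $v\neq0$ in its kernel. Then
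\[
d^2\Phi_{n'}(v,v)=0\qquad\text{for all }n'\in T_0,
\]
since otherwise $d^2\Phi_{n+un'}$ would have larger rank for small $u\in\Q_p^\times$. So the linear form $n'\mapsto\Tr(c\,d^2\Phi_{n'}(v,v))$ on $T$ factors through $n'\mapsto d\Phi_{n'}(t_0)$. It is therefore equal to $-\Tr d\Phi_{n'}(w_c)$ for some tangent vector $w_c$. We have found a nonzero solution of \eqref{eq:second} on $Z_m$.

The equations are invariant under $(v,w)\mapsto(pv,p^2w)$. So we may assume that the largest of the numbers $|v_C|^2$ and $|w_{c,C}|$ lies in $(p^{-2},1]$. If this happens for infinitely many $m$, the limit procedure above produces a nonzero solution on the whole chart, which contradicts \cref{lem:rigid}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of \cref{thm:webs}]
The group $H^3(C_i,\Q_\ell(1))$ is dual to $H^1(C_i,\Q_\ell(1))$, which is spanned by the Kummer classes of constants $a\in K^\times$. As $\lambda$ is orthogonal to the regulators of the cycles $\phi_{i*}(C_i,a)$, we get $\lambda|_{C_i}=0$. We may thus discard the curves which meet no edge, and then replace $Z$ by the web $Z'$ of \cref{prop:net}.

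After scaling, $\lambda$ is an integral class whose restrictions to the $C_i$ vanish integrally. By \eqref{eq:web}, $\lambda|_Z=[b]$ for some $b\in\Z_\ell^E$. By (W1), we have to show that $b\cdot n=0$ for every null $\Z_\ell$-flow $n$. Let $N$ kill the torsion of all $J_{i,t}(K)$ for $t$ near $t_0$. We fix $r$ and will prove that
\begin{equation}
\label{eq:goal}
N\,b\cdot n\equiv0\mod\ell^r .
\end{equation}
By proper base change, the identity $\lambda|_Z=[b]$ with coefficients in $\Z/\ell^r(1)$ holds over the henselisation of $S$ at $t_0$, and hence over an \'etale neighbourhood. So there is a neighbourhood $U$ of $t_0$ in $S(K)$ such that
\begin{equation}
\label{eq:constancy}
\lambda|_{Z_t}=[b]\ \text{ in }H^3(Z_t,\Z/\ell^r(1))\qquad\text{for all }t\in U.
\end{equation}

Assume first that all maps are unramified, and let $n'$ be a nondegenerate $\Z_p$-flow. If $\ell=p$, then $n+un'$ is nondegenerate for all but finitely many $u\in\Z_p$. So we may assume that $n$ is nondegenerate and take $n'=n$. For any $\ell$, there are now integral flows $m\equiv n\bmod\ell^r$ which are $p$-adically as close to $n'$ as we like. By the implicit function theorem, we find such an $m$ and a point $t\in U$ with $\nu_m(t)=0$. Then all divisors $\partial_i(Nm)$ on $Z_t$ are principal. By \cref{lem:pairing} and \eqref{eq:constancy}, the number $N\,b\cdot m$ is congruent to the pairing of $\lambda$ with a regulator, which is zero. This proves \eqref{eq:goal}, and hence the theorem for unramified good webs.

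In general, \cref{lem:defspace} provides points $t\in U$ arbitrarily close to $t_0$ at which all maps are unramified. If $\ell=p$, then $\nu_n(t)$ tends to zero as $t\to t_0$. By \cref{prop:net}(i), we can therefore choose $t$ and a flow $m\equiv n\bmod p^r$ which is null at $t$. If $\ell\neq p$, we take $m=n$. By the case already treated, $\lambda|_{Z_t}$ is torsion. Applying (W2) and \cref{lem:pairing} to $Nm$, we obtain \eqref{eq:goal} again.
\end{proof}

\section{Comparing flat cohomology and the Bloch--Kato subspace}
\label{sect:flat}

In this section, $X$ is again an arbitrary surface and $V=H^2(\ol X,\Q_p(1))$. We determine which classes extend to a semistable model. Comparisons of this kind go back to Langer \cite{La}, see also \cite{NN}. We include a proof, valid for all $p$, of the form that we need.

\begin{thm}
\label{thm:flat}
Let $\cX$ be a projective strictly semistable model of $X$ and assume $X(K)\neq\emptyset$. The image of $H^3(\cX,\Q_\ell(1))\to H^3(X,\Q_\ell(1))$ is everything if $\ell\neq p$. If $\ell=p$, it meets $H^1(K,V)$ exactly in $H^1_g(K,V)$.
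\end{thm}

\subsection{Webs detect the dual exponential}

\begin{prop}
\label{prop:detect}
If $\lambda\in H^1(K,V)\subset H^3(X,\Q_p(1))$ vanishes on all webs of some chart, then $\lambda\in H^1_g(K,V)$.
\end{prop}
\begin{proof}
Represent $\exp^*\lambda\in F^1H^2_\dR(X)$ by a \v{C}ech cocycle $(\omega_\beta,\eta_{\beta\beta'})$ of $\Omega^{\geq1}_X$, so that $d\eta_{\beta\beta'}=\omega_{\beta'}-\omega_\beta$. Shrink the chart so that \cref{prop:triangle} applies, and choose a primitive $b$ of $\omega_0$.

Let $Z$ be a web of the chart. By assumption, $\lambda$ lifts to $H^3(X,Z;\Q_p(1))$. The image of a lift in $H^3(\ol X,\ol Z;\Q_p(1))$ comes from $H^2(\ol Z,\Q_p(1))=\bigoplus_i\Q_p$. Chern classes of line bundles on the $C_i$ lift to $H^2(Z,\Q_p(1))$ and span this space. We can therefore choose a geometrically trivial lift. It defines a class
\[
\lambda_Z\in H^1\bigl(K,H^2(\ol X,\ol Z;\Q_p(1))\bigr)
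\]
mapping to $\lambda$. Then $\exp^*\lambda_Z\in F^1H^2_\dR(X,Z)$ lifts $\exp^*\lambda$. So it is represented by our cocycle together with trivialisations $a_C$ of $\eta$ on the curves of $Z$.

Let $\gamma$ be a triangle in $Z$. The functional $\pi_\gamma$ of \cref{prop:triangle} lies in $D_\cris^{\varphi=1}$, so it is killed by $\exp$. Therefore
\[
\Tr\oint_\gamma(a-b)=\Tr\pi_\gamma(\exp^*\lambda_Z)=0 .
\]
These are affine-linear equations in the $a_C$, and we have solved every finite subsystem. So they can be solved for all curves of the chart at once. By \cref{thm:gluing}, there is a trivialisation $\alpha$ of $\eta$ on $X$ with $d\alpha_0=\omega_0$ on $B$. Then $d\alpha_\beta=\omega_\beta$ for all $\beta$, which means $\exp^*\lambda=0$.
\end{proof}

\subsection{Classes on a model}

Let $\cX$ be as in \cref{thm:flat}, with special fibre $Y=\bigcup Y_j$. Let $\chi\in H^1(k,\Z_\ell)$ be the unramified character for which $\chi\cup a\in H^2(K,\Z_\ell(1))=\Z_\ell$ is the valuation of $a\in K^\times$.

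For a smooth proper connected curve $\tilde z$ over $k$, the trace identifies $H^3(\tilde z,\Z_\ell(1))$ with $\Z_\ell$ and sends $\chi\cup c_1(\mathcal M)$ to $\deg_k\mathcal M$. Restricting a class $\lambda\in H^3(\cX,\Q_\ell(1))$ to the normalisations of the curves in $Y$ thus defines a linear form
\[
\deg_\lambda\colon Z_1(Y)\rightarrow\Q_\ell .
\]
On $Y_j$, it is given by cup product with the cycle class, see \cite{Mi,Gr} for $\ell=p$. So it respects linear equivalence on each $Y_j$.

Let $C\subset X$ be a smooth geometrically connected curve such that $\deg_\lambda$ kills the special fibre of its closure. Let $\tilde\cC$ be a resolution of the closure which is an isomorphism over its regular locus. The radical of the intersection form on the components of $\tilde\cC_k$ is spanned by the fibre. Hence there is a vertical $\Q_\ell$-divisor $F_C$ on $\tilde\cC$ such that
\[
F_C\cdot z=\deg_\lambda(z)
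\]
for every component $z$ of $\tilde\cC_k$, where $z$ is pushed forward to $Y$ on the right. For $x\in C(K)$, let $F_C(x)$ be the intersection number of $F_C$ with the closure of $x$.

\begin{lem}
\label{lem:potential}
If $Z$ is a web consisting of such curves, then $\lambda|_Z=\pm[\delta F]$, where $(\delta F)_e=F(x_e^+)-F(x_e^-)$.
\end{lem}
\begin{proof}
Define $R\Gamma(\mathcal Z)$ like $R\Gamma(Z)$, using the models $\tilde\cC_i$ and the sections given by the edges. We have $H^2(\cO_K,\Z_\ell(1))=0$, so $H^3(\mathcal Z,\Q_\ell(1))$ injects into $\bigoplus_iH^3(\tilde\cC_i,\Q_\ell(1))$.

Integral vertical divisors $F_i$ give line bundles $\cO(F_i)$, which we can glue along the sections. The result has a Chern class $c\in H^2(\mathcal Z,\Z_\ell(1))$. On the generic fibre, the $\cO(F_i)$ are trivial and the gluing maps are elements $u_e\in K^\times$ of valuation $\pm(\delta F)_e$. So $c|_Z$ is the image of the Kummer classes of the $u_e$, and $(\chi\cup c)|_Z=\pm[\delta F]$. By linearity, we obtain such a class $c$ for our $\Q_\ell$-divisors. The classes $\lambda$ and $\chi\cup c$ have the same degree on every vertical curve, so they agree on $\mathcal Z$ by \cref{lem:topdegree}.
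\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of \cref{thm:flat}]
Let $Y_I$ denote the intersections of the components of $Y$. By the Weil conjectures, $H^a(Y_I,\Q_\ell(m))=0$ unless $a\in\{2m,2m+1\}$. This also holds for $\ell=p$ and $m\geq0$, see \cite{Mi}.

If $\ell\neq p$, purity shows that $H^4_Y(\cX,\Q_\ell(1))$ is built from subquotients of the groups $H^{3-|I|}(Y_I,\Q_\ell(1-|I|))$. These vanish, which proves the first assertion.

Let $\ell=p$ and let $P\subset H^1(K,V)$ be the space of classes which extend to $\cX$. We first show that $P\subset H^1_g$. Take $x\in X(K)$. It reduces to a smooth point $x_0$ of $Y$. For a high power $\cL$ of a relatively ample bundle, there is a divisor $\cC\in|\cL|$ through $x$ which contains no $Y_j$, is smooth over $\cO_K$ at $x_0$ and has smooth generic fibre. Perturbing its equation, we obtain a chart at $x$ such that the closures of all its curves have special fibre $\cC_k$ and all points of $B$ reduce to $x_0$.

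Let $\lambda\in H^3(\cX,\Q_p(1))$ extend a class in $P$. The restriction of $\chi\cup c_1(\cL)$ to $X$ is an unramified class in $H^1(K,V)$, so it lies in $H^1_g$. After subtracting a multiple of $\chi\cup c_1(\cL)$, we may thus assume $\deg_\lambda(\cC_k)=0$. For each curve $C$ of the chart, the function $F_C$ is constant on $C\cap B$, since all these points reduce to the same smooth point of the special fibre. So, on any web of the chart, $\delta F$ is the image under $\delta$ of constant classes, and $[\delta F]=0$. \cref{lem:potential} and \cref{prop:detect} give $\lambda|_X\in H^1_g$.

By \eqref{eq:codim}, it remains to prove that the codimension of $P$ in $H^1(K,V)$ is at most $\dim_{\Q_p}H^2_\dR(X)/F^2$. This codimension is at most the dimension of $H^4_Y(\cX,\Q_p(1))$. By Sato's duality theorem \cite[Thm.\ 10.1.1]{Sa}, the finite group $H^4_Y(\cX,\mu_{p^r})$ is dual to $H^3(\cX,\Z/p^r(2))$. Here, $\Z/p^r(2)$ is the $p$-adic \'etale Tate twist, which agrees with the syntomic complex by Bhatt--Mathew \cite{BM}. The Beilinson fibre square \cite[Thm.\ 6.17]{AMMN} for the quasisyntomic formal completion of $\cX$, together with Zariski descent and formal GAGA, gives an exact sequence
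\[
H^2(X,\Omega^{\leq1}_X)\rightarrow H^3(\cX,\Q_p(2))\rightarrow H^3(\cX_{p=0},\Q_p(2)).
\]
Rational syntomic cohomology satisfies cdh descent in characteristic $p$, see \cite[\S4]{EM}. So the last group is built from the groups $H^a(Y_I,\Q_p(2))$ with $a\leq3$, and it vanishes. The first group is $H^2_\dR(X)/F^2$. This is the required bound.
\end{proof}

\section{Finiteness of torsion zero-cycles}
\label{sect:finite}

We now prove the two results announced at the beginning of the introduction.

\begin{thm}
\label{thm:main}
Let $X$ be a surface of Kodaira dimension zero over $K$. Then the torsion subgroup of $\CH_0(X)$ is finite.
\end{thm}

\begin{thm}
\label{thm:regulator}
Let $X$ be a K3 surface or an abelian surface over $K$. The image of $\CH^2(X,1)\otimes\Q_p$ in $H^1(K,H^2(\ol X,\Q_p(2)))$ contains $H^1_f$. It equals $H^1_g$ if $X$ is a K3 surface with a smooth projective model over $\cO_K$.
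\end{thm}

In the next two subsections, $X$ is a K3 surface and $f\colon X'\to X$ is a generically finite morphism from a surface with a projective strictly semistable model $\cX$. We assume that $X'(K)\neq\emptyset$ and that the components $Y_j$ of the special fibre $Y$ are geometrically irreducible. Such an $f$ exists after a finite extension of $K$ by de Jong \cite{dJ}. Note that, by the projection formula, a class orthogonal to the image of the regulator remains so over every finite extension of $K$.

\subsection{Curves on an alteration}

\begin{lem}
\label{lem:good}
Let $L$ be a high enough power of an ample bundle on $X'$. For all $C$ in a dense Zariski open subset of $|L|$, the map $f|_C$ is good.
\end{lem}
\begin{proof}
Over the locus where $f$ is finite, the pairs of distinct points with the same image form a variety of dimension at most $2$. Containing a given pair imposes two conditions on $C$. So a general $C$ contains finitely many pairs, and $f|_C$ is birational onto its image.

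Let $\Delta$ be the divisorial part of the zero scheme of $df$. The induced map $T_{X'}\to f^*T_X(-\Delta)$ is generically injective and vanishes at finitely many points. The tangent directions in its kernel thus form a variety of dimension at most $1$, and a general $C$ is tangent to none of them. Hence the ramification divisor of $f|_C$ is $\Delta|_C$. The divisor $\Delta$ is contracted by $f$, so $h^0(X',\cO(\Delta))=1$. As $H^1(X',\cO(\Delta)\otimes L^{-1})=0$ for high powers, $h^0(C,\cO(\Delta))=1$.
\end{proof}

We call such curves on $X'$ good as well. A web of good curves on $X'$ whose edges lie in the \'etale locus of $f$ defines a good web on $X$, so \cref{thm:webs} applies to it.

\subsection{Degrees on vertical curves}

\begin{prop}
\label{prop:vertical}
Let $\lambda_0\in H^3(X,\Q_\ell(1))$ be orthogonal to the image of the regulator. Then $f^*\lambda_0$ extends to $\cX$. For every extension $\lambda$, there are $c_j\in\Q_\ell$ such that $\deg_\lambda(z)=\sum_jc_j\,(Y_j\cdot z)$ for all curves $z\subset Y$.
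\end{prop}
\begin{proof}
If $\ell=p$, the class $\lambda_0$ is geometrically trivial because $H^3(\ol X)=0$. It lies in $H^1_g$ by \cref{thm:webs} and \cref{prop:detect}, and hence so does $f^*\lambda_0$. For every $\ell$, \cref{thm:flat} now provides an extension $\lambda$. In what follows, we freely replace $K$ by finite unramified extensions, which only rescales $\deg_\lambda$. We also use that the lifts of a given equation from $Y$ to $\cX$ are Zariski dense in the linear system on $X'$.

\emph{Step 1: normalisation.} Let $\cL$ be a high power of a relatively ample bundle, and let $\cC\in|\cL|$ be flat over $\cO_K$ with good generic fibre $C$. Write $\lambda=\lambda'+c\,\chi\cup c_1(\cL)$ with $\deg_{\lambda'}(\cC_k)=0$. Then $\lambda'|_C=0$ by \cref{lem:potential} and $\lambda|_C=0$ by \cref{thm:webs}. Pairing with a uniformiser of $K$ shows that $c=0$. Thus $\sum_j\deg_\lambda(\cL\cdot Y_j)=0$.

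The symmetric matrix $(\cL\cdot Y_i\cdot Y_j)$ has kernel spanned by $(1,\dots,1)$. Subtracting from $\lambda$ a combination of the classes $\chi\cup c_1(\cO(Y_j))$, which vanish on $X'$, we may therefore assume
\begin{equation}
\label{eq:normalised}
\deg_\lambda(\cL\cdot Y_j)=0\qquad\text{for all }j.
\end{equation}
We claim that $\deg_\lambda=0$ now. By Bertini's theorem and linear equivalence, it suffices to show that $\deg_\lambda(z)=0$ for a smooth irreducible curve $z\subset Y_j$ which is not in the singular locus of $Y$.

\emph{Step 2: two curves.} Replace $\cL$ by a high power. A general section of $\cL|_Y$ vanishing on $z$ cuts out a generically smooth curve. Lift it to a divisor $\cC\in|\cL|$ with good generic fibre $C$. The components of $\tilde\cC_k$ are the strict transforms of the components of $\cC_k$, which have multiplicity one, and exceptional curves. We will show that $F_C$ has the same coefficient on all strict transforms. This suffices. After subtracting a multiple of the fibre, $F_C$ is then supported on the exceptional curves and orthogonal to all of them. So it is zero, and $\deg_\lambda(z)=0$.

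Choose $\cD\in|\cL|$ such that each $\cD\cap Y_j$ is smooth and geometrically irreducible, and such that $\cD_k$ meets $\cC_k$ transversally at smooth points of $Y$. We may assume that its generic fibre $D$ is good and that $f$ is \'etale along $C\cap D$. By \eqref{eq:normalised}, we can take $F_D=0$. After an unramified extension, the points of $C\cap D$ are rational, and every component of $\cC_k$ contains the reduction of one of them. It remains to prove that $F_C(x)=F_C(y)$ for all $x,y\in C\cap D$.

\emph{Step 3: comparison of two points.} Choose a chart at $x$ with $C_1=C$, $C_2=D$ and $C_3$ a small perturbation of $C$. Take it so small that its curves are good and have closures with special fibre $\cC_k$ or $\cD_k$, that $f$ is \'etale on $B$, and that all points of $B$ have the same reduction. To the webs of this chart, add the edge $y$ between $C$ and $D$.

By \cref{thm:webs} and \cref{lem:potential}, we have $[\delta F]=0$ on each of the resulting finite webs. By \eqref{eq:web}, there are thus classes $\beta_E\in H^2(E,\Q_\ell(1))$, for all curves $E$ of the chart at once, with $\delta\beta=\delta F$. The edges $x$ and $y$ between $C$ and $D$ give
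\begin{equation}
\label{eq:bigon}
F_C(y)-F_C(x)=\bigl(\beta_C(y)-\beta_C(x)\bigr)-\bigl(\beta_D(y)-\beta_D(x)\bigr).
\end{equation}
If $\ell\neq p$, the right-hand side vanishes by (W3).

If $\ell=p$, let $a_E$ be the $1$-form attached to $\beta_E$ in (W3). Each $F_E$ is constant on $E\cap B$, so $\delta F$ pairs to zero with every triangle. Hence $\Tr\oint_\gamma a=0$ for all triangles $\gamma$. By \cref{thm:gluing}, the forms $a_C$ and $a_D$ are restrictions of one regular $1$-form $\alpha$ on $X'$. Both brackets in \eqref{eq:bigon} are then equal to $\Tr\langle\alpha,\log[y-x]\rangle$, computed on the Albanese variety of $X'$. So $F_C(x)=F_C(y)$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{thm}
\label{thm:bounded}
Let $X$ be a K3 surface and let $\lambda_0\in H^3(X,\Z_\ell(1))$ be orthogonal to the image of the regulator. Then $N\lambda_0$ is orthogonal to $N^1H^3(X,\Q_\ell/\Z_\ell(2))$ for some integer $N\geq1$.
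\end{thm}
\begin{proof}
Pullback along a finite extension of $K$ or along $f$ multiplies the pairing by the degree and preserves the property of being supported on a curve. So it suffices to prove the assertion for $f^*\lambda_0$, with $f$ as above.

The classes $\chi\cup c_1(\cO(Y_j))$ vanish on $X'$. By \cref{prop:vertical}, a nonzero multiple of $f^*\lambda_0$ is therefore the restriction of a class $\lambda\in H^3(\cX,\Z_\ell(1))$ with $\deg_\lambda=0$. Let $C\subset X'$ be any reduced curve. By \cref{lem:topdegree}, the reduction of $\lambda$ modulo $\ell^r$ vanishes on the closure of $C$, and hence on $C$, for every $r$. Its cup product with any class supported on $C$ is thus zero.
\end{proof}

\begin{proof}[Proof of \cref{thm:main}]
Let $X$ be a K3 surface and fix $\ell$. The group $H^3(X,\Z_\ell(1))$ is the Pontryagin dual of $H^3(X,\Q_\ell/\Z_\ell(2))$. The annihilator $A$ of $\CH^2(X,1)\otimes\Q_\ell/\Z_\ell$ consists of the classes orthogonal to the image of the regulator. It is a finitely generated $\Z_\ell$-module. So by \cref{thm:bounded}, there is an integer $N\geq1$ such that $NA$ annihilates the middle term of \eqref{eq:ms}. By duality, $N$ kills $\CH_0(X)\{\ell\}$, and this group is finite. For almost all $\ell$, it is also divisible by the theorem of Saito--Sato, and hence zero. This proves the theorem for K3 surfaces.

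In general, it suffices to bound the exponent of the torsion. By the projection formula and the birational invariance of $\CH_0$, we may extend $K$ and replace $X$ by a surface which dominates it. By the classification of surfaces, only abelian surfaces $X$ remain. Let $\iota=[-1]$ and let $z\in\CH_0(X)$ be torsion. The cycle $z+\iota_*z$ is the pullback of a torsion cycle on the Kummer surface, so its order is bounded.

Over any algebraically closed field, $x\mapsto[x]-[-x]$ is a homomorphism to $\CH_0\otimes\Q$, because the third Pontryagin power of the group of zero-cycles of degree zero vanishes \cite{Bl}. Every point is the sum of two points on a fixed smooth ample curve $C$. Applying this to the generic point, as in Bloch--Srinivas \cite{BSr}, shows that a nonzero multiple of $1-\iota_*$ acts on $\CH_0(X)$ through $\Pic(C)\oplus\Pic(\iota C)$. This group has finite torsion. So the order of $z-\iota_*z$ is bounded as well, and hence so is that of $2z$.
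\end{proof}

\begin{proof}[Proof of \cref{thm:regulator}]
Let $X$ be a K3 surface and let $A\subset H^1(K,V)$ be the annihilator of the image of the regulator. By \cref{thm:webs} and \cref{prop:detect}, we have $A\subset H^1_g(K,V)$. So the image contains $H^1_e(K,V(1))$, which is $H^1_f(K,V(1))$ by \eqref{eq:codim}. The second cohomology of an abelian surface is a direct summand of that of its Kummer surface, cut out by algebraic correspondences. This gives the first assertion for abelian surfaces.

Now let $\cX$ be a smooth projective model of the K3 surface $X$. The image is contained in $H^1_g(K,V(1))$ by \cite[Thm.\ B]{NN}. It therefore suffices to show that $\dim A\leq\dim H^1_e(K,V)$. Using corestriction, we may assume $X(K)\neq\emptyset$. By \cite[\S3]{BK} and the Tate conjecture for the K3 surface $Y$, see \cite{MP,IIK},
\[
\dim H^1_g(K,V)/H^1_e(K,V)=\dim D_\cris(V)^{\varphi=1}=\operatorname{rank}\Pic(Y).
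\]
By \cref{thm:flat}, the space $H^3(\cX,\Q_p(1))$ surjects onto $H^1_g(K,V)$. The map $\lambda\mapsto\deg_\lambda$ from this space to $\Hom(\Pic Y,\Q_p)$ is surjective, since the classes $\chi\cup c_1(\mathcal M)$ for $\mathcal M\in\Pic Y$ lift to $\cX$ by \cref{lem:topdegree}. It kills the preimage of $A$ by \cref{prop:vertical} for $f=\mathrm{id}$. Hence $A$ has codimension at least $\operatorname{rank}\Pic(Y)$ in $H^1_g(K,V)$, as required.
\end{proof}

\appendix

\section{Frobenius invariance of small triangles}

Here we justify the use of Frobenius in the proof of \cref{prop:detect}, keeping the notation from there. The input is Shimizu's theorem \cite{Sh} that a de Rham $\Z_p$-local system $\mathbb L$ on a smooth rigid variety becomes horizontal semistable on a neighbourhood of any $K$-point $t_0$, after a finite extension of $K$. As explained by Betts--Stix in \cite[\S3]{BS}, it has the following consequence. For all $K$-points $t$ close to $t_0$, parallel transport $D_\dR(\mathbb L_{t_0})\cong D_\dR(\mathbb L_t)$ is induced by an isomorphism of the $(\varphi,N,G_K)$-modules $D_{\mathrm{pst}}$. In particular, it preserves $D_\cris^{\varphi=1}$.

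\begin{prop}
\label{prop:triangle}
For every triangle $\gamma$ in a sufficiently small chart, there is an element
\[
\pi_\gamma\in D_\cris\bigl(H^2(\ol X,\ol\gamma;\Q_p)^\vee\bigr)^{\varphi=1}\subset H^2_\dR(X,\gamma)^\vee
\]
with the following property. If a class in $F^1H^2_\dR(X,\gamma)$ is represented by a cocycle $(\omega_\beta,\eta_{\beta\beta'})$ and trivialisations $a$ of $\eta$ on the three curves, and if $db=\omega_0$, then its value under $\pi_\gamma$ is $\oint_\gamma(a-b)$.
\end{prop}
\begin{proof}
The triangles form an algebraic family over an \'etale neighbourhood $S$ of $t_0=(C_1,C_2,C_3)$ in $|L|^3$. It is a diagram of smooth proper $S$-schemes, consisting of $X\times S$, three curves and three sections. The groups $H^2(\ol X,\ol\gamma;\Z_p)$ modulo torsion form a local system $\mathbb L$ on $S$. Scholze's relative comparison isomorphism \cite[Thm.\ 8.8]{Sch} is induced by functorial maps of complexes, so it passes to the finite limits defining $R\Gamma(X,\gamma)$. Hence $\mathbb L$ is de Rham, and $D_\dR(\mathbb L)$ is the bundle of the spaces $H^2_\dR(X,\gamma)$ with its Gauss--Manin connection.

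Over a small polydisc around $t_0$, restrict the diagram to an open polydisc in $X$ around $x$. Each term becomes a family of open polydiscs, of dimension $2$, $1$ or $0$. By the Poincar\'e lemma, the restricted diagram has the same relative de Rham cohomology as the constant diagram in which every term is a point. The group $H^2$ of that diagram is the first cohomology of a circle, so it has rank one and trivial connection. Restriction therefore defines a horizontal functional $\pi_\gamma$. Subtracting the coboundaries of $b$ and of primitives of $a-b$ on the three discs shows that it is given by the stated formula, for a suitable orientation.

At $t_0$, all three vertices equal $x$. So the constant diagram maps algebraically to the diagram of $(X,\gamma)$, and $\pi_\gamma$ is the pullback along this map. It is thus the de Rham realisation of a Galois invariant functional, and lies in $D_\cris^{\varphi=1}$. By Shimizu's theorem, the same holds near $t_0$.
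\end{proof}

\section{Flat cohomology in top degrees}

\begin{lem}
\label{lem:topdegree}
Let $\cC$ be a proper flat $\cO_K$-scheme whose reduced special fibre $Y$ has dimension $d$, and let $N=\ell^r$. The map $H^a(\cC,\mu_N)\to H^a(Y,\mu_N)$ is surjective for $a=d+1$ and injective for $a=d+2$. If $d=1$, then $H^3(\cC,\mu_N)$ injects into $H^3(\tilde Y,\mu_N)$, where $\tilde Y$ is the normalisation of $Y$.
\end{lem}
\begin{proof}
The flat cohomology of $\mu_N$ is the \'etale cohomology of the complex $\G_m\xrightarrow{N}\G_m$. Its cohomology sheaves are torsion, so by proper base change we may restrict it along $i\colon Y\to\cC$. Let $\mathcal U$ be the kernel of the surjection $i^{-1}\G_m\to\G_{m,Y}$. For the first assertion, we have to show that
\[
H^{d+2}(Y,\mathcal U[N])=0\qquad\text{and}\qquad H^{d+1}(Y,\mathcal U/N)=0.
\]
If $\ell\neq p$, both sheaves vanish. Let $\ell=p$. The $p$-cohomological dimension of $Y$ is at most $d+1$. So the first group vanishes, and $H^{d+1}$ is right exact on $p$-primary torsion sheaves. By Hensel's lemma, $\mathcal U/N$ is a quotient of $\mathcal U/(1+p^m\cO)$ for large $m$. This sheaf has a finite filtration whose graded pieces are coherent $\cO_Y$-modules, and these have no cohomology in degree $d+1$.

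Now let $d=1$ and let $\nu\colon\tilde Y\to Y$ be the normalisation. The cokernel of $\G_m\to\nu_*\G_m$ is supported at finitely many points. Its stalks are the geometric points of smooth connected commutative algebraic groups over finite fields. By Lang's theorem, it has no higher cohomology. Hence $H^3(Y,\mu_N)$ injects into $H^3(\tilde Y,\mu_N)$.
\end{proof}

\begin{thebibliography}{AMMN}

\bibitem[AMMN]{AMMN} B.~Antieau, A.~Mathew, M.~Morrow, T.~Nikolaus, \emph{On the Beilinson fiber square}, Duke Math.\ J.\ \textbf{171} (2022).

\bibitem[AC]{AC} E.~Arbarello, M.~Cornalba, \emph{Su una congettura di Petri}, Comment.\ Math.\ Helv.\ \textbf{56} (1981).

\bibitem[As1]{As10} M.~Asakura, \emph{Quintic surface over $p$-adic local fields with infinite $p$-primary torsion in the Chow group of $0$-cycles}, arXiv:1005.3362.

\bibitem[As2]{As11} M.~Asakura, \emph{A question on image of syntomic regulator on $\CH^2(X,1)$}, arXiv:1109.1635.

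\bibitem[ASai]{ASai} M.~Asakura, S.~Saito, \emph{Surfaces over a $p$-adic field with infinite torsion in the Chow group of $0$-cycles}, Algebra Number Theory \textbf{1} (2007).

\bibitem[ASat]{ASat} M.~Asakura, K.~Sato, \emph{Syntomic cohomology and Beilinson's Tate conjecture for $K_2$}, arXiv:0904.3672.

\bibitem[BS]{BS} L.~A.~Betts, J.~Stix, \emph{Galois sections and $p$-adic period mappings}, arXiv:2204.13674.

\bibitem[BM]{BM} B.~Bhatt, A.~Mathew, \emph{Syntomic complexes and $p$-adic \'etale Tate twists}, Forum Math.\ Pi \textbf{11} (2023).

\bibitem[Bl]{Bl} S.~Bloch, \emph{Some elementary theorems about algebraic cycles on abelian varieties}, Invent.\ Math.\ \textbf{37} (1976).

\bibitem[BK]{BK} S.~Bloch, K.~Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990.

\bibitem[BSr]{BSr} S.~Bloch, V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer.\ J.\ Math.\ \textbf{105} (1983).

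\bibitem[CGL]{CGL} X.~Chen, F.~Gounelas, C.~Liedtke, \emph{Curves on K3 surfaces}, Duke Math.\ J.\ \textbf{171} (2022).

\bibitem[CL]{CL} X.~Chen, J.~D.~Lewis, \emph{Indecomposable $K_1$ and the Hodge-$\mathcal D$-conjecture for K3 and abelian surfaces}, arXiv:math/0212314.

\bibitem[CT]{CT} J.-L.~Colliot-Th\'el\`ene, \emph{Groupe de Chow des z\'ero-cycles sur les vari\'et\'es $p$-adiques}, S\'eminaire Bourbaki, arXiv:1004.1371.

\bibitem[CTR]{CTR} J.-L.~Colliot-Th\'el\`ene, W.~Raskind, \emph{Groupe de Chow de codimension deux des vari\'et\'es d\'efinies sur un corps de nombres: un th\'eor\`eme de finitude pour la torsion}, Invent.\ Math.\ \textbf{105} (1991).

\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ.\ Math.\ IH\'ES \textbf{83} (1996).

\bibitem[DvdD]{DvdD} J.~Denef, L.~van den Dries, \emph{$p$-adic and real subanalytic sets}, Ann.\ of Math.\ \textbf{128} (1988).

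\bibitem[EM]{EM} E.~Elmanto, M.~Morrow, \emph{Motivic cohomology of equicharacteristic schemes}, arXiv:2309.08463.

\bibitem[Gr]{Gr} M.~Gros, \emph{Classes de Chern et classes de cycles en cohomologie de Hodge--Witt logarithmique}, M\'em.\ Soc.\ Math.\ France \textbf{21} (1985).

\bibitem[IIK]{IIK} K.~Ito, T.~Ito, T.~Koshikawa, \emph{CM liftings of K3 surfaces over finite fields and their applications to the Tate conjecture}, Forum Math.\ Sigma \textbf{9} (2021).

\bibitem[La]{La} A.~Langer, \emph{Local points of motives in semistable reduction}, Compositio Math.\ \textbf{116} (1999).

\bibitem[MP]{MP} K.~Madapusi Pera, \emph{The Tate conjecture for K3 surfaces in odd characteristic}, Invent.\ Math.\ \textbf{201} (2015).

\bibitem[Mi]{Mi} J.~S.~Milne, \emph{Values of zeta functions of varieties over finite fields}, Amer.\ J.\ Math.\ \textbf{108} (1986).

\bibitem[Mo]{Mo} A.~Mokrane, \emph{La suite spectrale des poids en cohomologie de Hyodo--Kato}, Duke Math.\ J.\ \textbf{72} (1993).

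\bibitem[NN]{NN} J.~Nekov\'a\v{r}, W.~Nizio{\l}, \emph{Syntomic cohomology and $p$-adic regulators for varieties over $p$-adic fields}, Algebra Number Theory \textbf{10} (2016).

\bibitem[SS]{SS} S.~Saito, K.~Sato, \emph{A finiteness theorem for zero-cycles over $p$-adic fields}, Ann.\ of Math.\ \textbf{172} (2010).

\bibitem[Sa]{Sa} K.~Sato, \emph{$p$-adic \'etale Tate twists and arithmetic duality}, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ \textbf{40} (2007).

\bibitem[Sch]{Sch} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math.\ Pi \textbf{1} (2013).

\bibitem[Sh]{Sh} K.~Shimizu, \emph{A $p$-adic monodromy theorem for de Rham local systems}, Compos.\ Math.\ \textbf{158} (2022).

\bibitem[Sp]{Sp} M.~Spie{\ss}, \emph{On indecomposable elements of $K_1$ of a product of elliptic curves}, $K$-Theory \textbf{17} (1999).

\bibitem[Sr1]{Sr1} R.~Sreekantan, \emph{Higher Chow cycles on Abelian surfaces and a non-Archimedean analogue of the Hodge-$\mathcal D$-conjecture}, arXiv:1102.1701.

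\bibitem[Sr2]{Sr2} R.~Sreekantan, \emph{Abelian surfaces and the non-Archimedean Hodge-$\mathcal D$-conjecture: the semi-stable case}, arXiv:2208.08318.

\bibitem[Vo]{Vo} C.~Voisin, \emph{Torsion points of sections of Lagrangian torus fibrations and the Chow ring of hyper-K\"ahler manifolds}, Geometry of Moduli, Abel Symp.\ \textbf{14}, Springer, 2018.

\end{thebibliography}
\end{document}
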